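\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setlist{nosep,topsep=2pt,leftmargin=*}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Grade}{\texttt{Grade}}

\title{Fast Byzantine Agreement over Public Channels\\ Requires Key Agreement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Do parties who share no secrets need public-key cryptography to reach agreement quickly? We show that they do, when the adversary reads all messages and can corrupt a sender before its message is delivered. If infinitely-often key agreement does not exist, then every efficient $n$-party agreement protocol that tolerates $t$ faults takes $\Omega\big(t/\sqrt{n\log(2+t/\sqrt n)}\big)$ expected rounds. The attack runs in polynomial time, causes only crashes, and never sees a party's state. It allows a common reference string and a public-key infrastructure, and it does not restrict how the protocol uses cryptography. In particular, agreement in a constant expected number of rounds with linear resilience implies infinitely-often key agreement. We match the bound up to logarithmic factors. From one-way functions alone and with no setup, we obtain Byzantine agreement for $t<n/3$ in $O(1+t\log n/\sqrt n)$ expected rounds. For linear $t$, the best previous bound in this setting was $O(n/\log n)$. Both bounds hold for every $n$ as the security parameter grows.
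\end{abstract}

\section{Introduction}

In Byzantine agreement, $n$ parties must settle on a common bit although up to $t$ of them are faulty. Deterministic protocols need $t+1$ rounds \cite{FL82}, whereas the randomized protocol of Feldman and Micali \cite{FM97} needs a constant number in expectation. Their protocol assumes private channels. On a public network these channels come from key agreement, a public-key primitive that has no black-box construction from one-way functions \cite{IR89}. Yet the agreement problem has no privacy requirement, so it is natural to ask whether key agreement is needed at all.

We study this question in a synchronous network with the following features.
\begin{itemize}
\item Channels are authenticated, but the adversary reads every message.
\item Parties may keep secrets and publish keys. No dealer gives them correlated secrets.
\item The adversary runs in polynomial time, so protocols can use commitments, signatures, hash functions and zero-knowledge proofs.
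\item The adversary is \emph{strongly adaptive}: it sees the messages of a round, and may then corrupt senders and stop those messages from arriving.
\end{itemize}

Little was known about this setting in the absence of public-key assumptions. The fastest protocols used no cryptography and took $O(1+\min\{t^2\log n/n,\ t/\log n\})$ rounds \cite{CC85,DP25}. The polynomial lower bounds \cite{BB98,Efr26} need an unbounded adversary that sees all internal states, and they do not cover a protocol that uses even one commitment. To our knowledge, a constant-round protocol from one-way functions had not been ruled out.

\subsection{Our Results and Techniques}

We determine the round complexity up to logarithmic factors. Key agreement is called \emph{infinitely-often} (io) if it is correct and secure for infinitely many values of the security parameter.

\begin{theorem}[Corollary~\ref{cor:expected}, rephrased]\label{thm:intro-lower}
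If io-key agreement does not exist, then every efficient agreement protocol over public channels that tolerates $t$ strongly adaptive crashes takes
$\Omega\big(t/\sqrt{n\log(2+t/\sqrt n)}\big)$ expected rounds.
\end{theorem}

This is the bound that Bar-Joseph and Ben-Or \cite{BB98} proved, and matched, for crashes in the full-information model. Thus cryptography that does not yield io-key agreement saves at most a constant factor against crashes. Against Byzantine faults, one-way functions do help.

\begin{theorem}[Theorem~\ref{thm:upper}, rephrased]\label{thm:intro-upper}
If one-way functions exist, then for $t<n/3$ there is a Byzantine agreement protocol over public channels, with no setup, that takes $O(1+t\log n/\sqrt n)$ expected rounds against a strongly adaptive adversary.
\end{theorem}

Table~\ref{tab:summary} compares the models. In both theorems $n$ is arbitrary but fixed while the security parameter $\lambda$ grows. When $n$ grows polynomially with $\lambda$, we prove a weaker statement: linear resilience in $O(1)$ expected rounds implies io-key agreement (Corollary~\ref{cor:growing}). We leave open the exact bound in that regime, and whether ``infinitely-often'' can be removed.

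\begin{table}[t]
\centering
\begin{tabular}{@{}lccl@{}}
\hline
 & \textbf{Crash} & \textbf{Byzantine} & \\
\hline
Full information & $\tilde\Theta(1+t/\sqrt n)$ & $\tilde\Theta(1+t^2/n)$ & \cite{BB98,DP25,Efr26}\\
One-way functions, no io-key agreement & $\tilde\Theta(1+t/\sqrt n)$ & $\tilde\Theta(1+t/\sqrt n)$ & this paper\\
Private channels & $O(1)$ & $O(1)$ & \cite{FM97}\\
\hline
\end{tabular}
\caption{Expected number of rounds for $t<n/3$ strongly adaptive faults.}
\label{tab:summary}
\end{table}

\smallskip\noindent\textbf{Why the full-information attack does not apply:}
That attack computes, for each state, what the best adversary can force from it. It also treats the messages of a round as independent random variables and applies concentration of measure. Both steps fail for cryptographic protocols. The required quantities are not efficiently computable. Moreover, once the parties have committed to their coins, the transcript determines all future messages, and no randomness is left to concentrate.

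\smallskip\noindent\textbf{A probability space of efficient tests:}
We take the joint distribution of all polynomial-time tests on all partial executions and pass to a limit in $\lambda$. In the limit, what can be efficiently computed from a transcript is a $\sigma$-algebra, and every measurable strategy is close to an efficient one. Without key agreement, what two disjoint groups of parties can compute is conditionally independent given this $\sigma$-algebra.

The limit space need not be a product space, since two messages together may reveal something that is not a function of what each reveals alone. We therefore prove the needed one-round lemma from conditional independence only. We reveal the messages one at a time and track the anticipated number of messages that must be hidden to force an outcome. Each message moves this forecast within an interval of length one. A valency argument then keeps the execution undecided.

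\smallskip\noindent\textbf{A coin that tolerates withheld openings:}
For the upper bound, the parties commit to their coins at the start, so that a faulty party can later do little but withhold an opening, which exposes it. Majority over the committed coins would fail, because faulty parties can commit to biased coins. We use the majority of $n^3$ parities, each taken over a committee of logarithmic size. Almost every committee has an honest member, and each party belongs to a small fraction of the committees.

\subsection{Related Work}

\noindent\textbf{Fast Agreement:}
Constant expected round complexity is known from private channels \cite{FM97,KK06} and from threshold cryptography \cite{CKS00,ADD+19}. Protocols whose only computational tools are signatures \cite{KK06} or hash functions \cite{DDL+24} still assume private channels. With secure erasures, key agreement provides such channels against adaptive corruptions \cite{BH92}, and our lower bound holds with or without erasures. Protocols that elect a leader by a verifiable lottery \cite{Mic17} need no private channels, but they assume that a message cannot be stopped once it has been seen. Abraham et al.\ \cite{ACD+19} show that the same distinction matters for communication complexity.

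\smallskip\noindent\textbf{Lower Bounds:}
The closest work is that of Bar-Joseph and Ben-Or \cite{BB98}. We follow their combination of valency with a one-round hiding game, which builds on Aspnes \cite{Asp98}, and we use the usual chains of similar executions \cite{AT99}. Efron \cite{Efr26} recently settled the full-information Byzantine case. Cohen et al.\ \cite{CHM+19} give attacks that work even with private channels; they bound the probability of halting within one or two rounds.

\smallskip\noindent\textbf{Computational Correlation:}
Haitner, Nissim, Omri, Shaltiel and Silbak \cite{HNO+20} prove that a two-party protocol either yields io-key agreement or has outputs that look independent given its transcript. Lemma~\ref{lem:independence} is their dichotomy in our limit space, and the idea of its proof is theirs. Haitner, Makriyannis and Omri \cite{HMO18} use the dichotomy to make an information-theoretic attack on two-party coin flipping efficient. We carry this approach to $n$ simultaneous senders and an adversary that intervenes in every round.

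\smallskip\noindent\textbf{Coin Flipping:}
Our protocol combines several known ideas: majorities of parities of committed bits \cite{ABC+85}, random committees \cite{Bra87}, gradecast \cite{FM97}, ignoring parties that gradecast exposes \cite{BDH10}, and local coins as a fallback \cite{Ben83}.

\section{Preliminaries}

\subsection{Model}

Each party $i\in[n]$ has an input bit and an independent private random tape $\omega_i$. Parties and adversaries are uniform probabilistic polynomial-time (PPT) machines in the security parameter $\lambda$. In each round every party composes its messages, and the adversary sees all of them before delivery. A \emph{crash adversary} may then crash some parties and choose which of their current messages arrive. A crashed party sends nothing afterwards. A \emph{Byzantine adversary} also learns the state of each party it corrupts and controls its current and later messages. At most $t$ parties are ever crashed or corrupted, and the others are \emph{honest}.

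Byzantine agreement requires that all honest parties output the same bit, and that this bit is $b$ if all honest inputs are $b$. For the lower bound we ask for less. An execution \emph{fails} if two honest outputs differ, or if all $n$ inputs equal $b$ and an honest party outputs $1-b$.

\begin{definition}[Round Complexity]
A protocol has \emph{round complexity at most} $E\ge1$ if, for every PPT adversary and all sufficiently large $\lambda$, it fails with probability at most $1/4$ and the last honest output comes after at most $E$ rounds in expectation.
\end{definition}

The lower bound allows a \emph{setup}. First a PPT algorithm samples a public reference string. Then each party publishes a key computed from this string and its own tape. The adversary chooses the inputs after seeing the setup.

\smallskip\noindent\textbf{Asymptotic Notation Convention:}
Unless stated otherwise, $n$ and $t$ are fixed and $\lambda\to\infty$. The constants in $O$ and $\Omega$ are absolute, and $\tilde\Theta$ hides powers of $\log n$. We write $\bar A=[n]\setminus A$.

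\subsection{Key Agreement}

Let $\Lambda\subseteq\mathbb N$ be infinite. A PPT two-party protocol with output bits $X,Y$ is an \emph{$(s,a)$-key agreement on $\Lambda$} if two conditions hold. First, $\Pr(X=Y)\ge\frac12+a$ for all large $\lambda\in\Lambda$. Second, every PPT algorithm given the transcript guesses $X$ with probability at most $\frac12+s$ for all large $\lambda\in\Lambda$. It is an \emph{io-key agreement} if, on some infinite $\Lambda$, both the probability of disagreement and every guessing advantage are negligible.

\begin{theorem}[Holenstein \cite{Hol06}, in the form used in \cite{HNO+20}]\label{thm:holenstein}
If there is an $(s,a)$-key agreement on an infinite set for positive constants with $s<a^2/10$, then io-key agreement exists.
\end{theorem}

\section{The Lower Bound without Key Agreement}

Throughout this section we assume that io-key agreement does not exist. We prove the following theorem.

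\begin{theorem}\label{thm:lower}
Consider a protocol in which every surviving party outputs a bit after $R-1$ rounds. Let $k\ge1$ be an integer with $R(k+1)\le t\le n-2$, and let $\delta=e^{-k^2/(2n)}$. For every $\eta>0$ there is a PPT crash adversary that makes the protocol fail with probability at least $1-2R\delta-\eta$ for infinitely many $\lambda$.
\end{theorem}

We first construct the limit space and prove its independence property. We then analyze a single round, and finally assemble the attack.

We make two harmless changes to the protocol. Each party sends the same string to everyone, namely the list of all its messages for that round. Also, we append a round $R$ in which each party sends its output.

\subsection{Positions and the Limit Space}

\begin{definition}[Position]
A \emph{position} $\alpha$ of depth $s\in\{0,\dots,R\}$ consists of an input vector, sets $[n]\supseteq S_1\supseteq\dots\supseteq S_{s+1}$, and sets $H_{u,j}$ with $S_{u+1}\subseteq H_{u,j}\subseteq S_u$ for $1\le u\le s$ and $j\in S_{u+1}$. Its \emph{live set} is $L(\alpha)=S_{s+1}$.
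\end{definition}

In round $u$ the parties in $S_u$ compose messages, and party $j\in S_{u+1}$ receives those of $H_{u,j}$. There are finitely many positions, and we run all of them on the same setup and tapes. The \emph{transcript} $T_\alpha$ consists of the setup, all messages composed in $\alpha$, and an infinite \emph{public tape} of random bits that the protocol does not use.

We use two operations on a position $\alpha$ with live set $L$.
\begin{itemize}
\item For $p\in L$, the position $\alpha-p$ is obtained by deleting $p$ from the live set. It has the same transcript as $\alpha$.
\item For $Z\subseteq L$, the position $\alpha[Z]$ is obtained by deleting $Z$ from the live set and then running one round without crashes. Its transcript is $T_\alpha$ together with the next messages of $L\setminus Z$.
\end{itemize}
Note that $(\alpha-p)[Z]=\alpha[Z\cup\{p\}]$. We write $\alpha\equiv\beta$ if the two positions have the same depth and live set, and each live party has the same view in both for every choice of setup and tapes. Both operations respect $\equiv$.

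\paragraph{Tests}
A \emph{test of type} $(\alpha,A)$, where $A\subseteq[n]$, is the output bit of a deterministic polynomial-time machine on $1^\lambda$, $T_\alpha$ and $\omega_A=(\omega_i)_{i\in A}$. The machine reads the public tape sequentially. There are countably many tests. By a diagonal argument, there is an infinite set $\Lambda$ along which the joint distribution of every finite family of tests converges. By Kolmogorov's extension theorem, the limits are the marginals of a probability measure $\mu$ on $\{0,1\}^{\text{tests}}$.

Let $\cF_\alpha(A)$ be the $\sigma$-algebra generated by the tests of type $(\alpha,A)$ and the $\mu$-null sets, and let $\cF_\alpha=\cF_\alpha(\emptyset)$. Statements about events are meant up to null sets. Two facts follow from the definition.
\begin{enumerate}[label=(F\arabic*)]
\item If $(T_\alpha,\omega_A)$ is computable in polynomial time from $(T_\beta,\omega_B)$, then $\cF_\alpha(A)\subseteq\cF_\beta(B)$.
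\item Every event in $\cF_\alpha(A)$ is arbitrarily close in $\mu$-measure to $\{\phi=1\}$ for some test $\phi$ of type $(\alpha,A)$. This holds because the tests of one type are closed under Boolean operations.
\end{enumerate}

\subsection{Conditional Independence}

The next lemma is the only place where we use the absence of key agreement.

\begin{lemma}\label{lem:independence}
For every $\alpha$ and $A$, the $\sigma$-algebras $\cF_\alpha(A)$ and $\cF_\alpha(\bar A)$ are conditionally independent given $\cF_\alpha$.
\end{lemma}
\begin{proof}
Suppose not. By (F2), there are tests $X$ of type $(\alpha,A)$ and $Y$ of type $(\alpha,\bar A)$ whose conditional joint law $\Pi$ given $\cF_\alpha$ is not almost surely a product law. A law $\pi$ on $\{0,1\}^2$ is a product exactly when $\det\pi=\pi_{00}\pi_{11}-\pi_{01}\pi_{10}$ vanishes. After replacing $Y$ by $1-Y$ if necessary, the support of the distribution of $\Pi$ contains a law of determinant $2a>0$. Choose $0<\epsilon<a/7$ with $7\epsilon<(a-7\epsilon)^2/10$. There is then a law $\pi$ with dyadic rational entries such that $\det\pi\ge a$ and the event $G_0=\{d_{\mathrm{TV}}(\Pi,\pi)<\epsilon\}$ has positive measure. By (F2), some test $G$ of type $(\alpha,\emptyset)$ satisfies $\mu(G=1)>0$ and $\mu(G_0\mid G=1)\ge1-\epsilon$.

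Let $T$ be $T_\alpha$ with the public tape cut to a polynomially long prefix that covers everything read by $X$, $Y$ and $G$. Let $D$ be any PPT distinguisher. For fixed bits $x,y$, the bit $D_{xy}=D(x,y,T)$ is a test of type $(\alpha,\emptyset)$ if $D$ takes its coins from the rest of the public tape. Hence
\[
\Big|\E_\mu\Big[D_{XY}-\sum_{x,y}\pi_{xy}D_{xy}\ \Big|\ G=1\Big]\Big|
=\Big|\E_\mu\Big[\sum_{x,y}(\Pi_{xy}-\pi_{xy})D_{xy}\ \Big|\ G=1\Big]\Big|\le2\epsilon .
\]
So for all large $\lambda\in\Lambda$, conditioned on $G=1$, replacing $(X,Y)$ by an independent sample from $\pi$ changes the acceptance probability of $D$ by at most $3\epsilon$.

Now let Alice simulate the parties in $A$ and Bob those in $\bar A$. Alice sends the reference string and the prefix of the public tape, and the two exchange the keys and the messages of $\alpha$. The transcript of such a run is $T$, Alice can compute $X$, and Bob can compute $Y$. They perform $\lambda$ independent runs and keep the first two with $G=1$. On $\Lambda$, these exist except with exponentially small probability. Call their results $(X,Y)$ and $(X',Y')$. Alice outputs $X$ if $X\ne X'$ and a fresh random bit otherwise. Bob outputs $Y$ if $Y\ne Y'$ and a fresh random bit otherwise.

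Suppose both pairs were replaced by independent samples from $\pi$. Then Alice's output would be uniform and independent of the transcript, and the outputs would agree with probability $\frac12+\det\pi$. Each replacement changes the acceptance probability of a PPT distinguisher by at most $3\epsilon$, because the other runs can be sampled efficiently. The protocol is therefore a $(7\epsilon,a-7\epsilon)$-key agreement on $\Lambda$. By Theorem~\ref{thm:holenstein}, io-key agreement exists, a contradiction.
\end{proof}

\subsection{Forcing an Outcome by Hiding Messages}

In the next lemma, $\cH_S$ represents what can be computed from the messages of $S$, and $P^b_Z$ is the event that hiding the messages of $Z$ achieves outcome $b$.

\begin{lemma}\label{lem:hiding}
Let $k<|L|\le n$, and let $(\cH_S)_{S\subseteq L}$ be $\sigma$-algebras that increase with $S$. Assume that for $i\notin S$, the $\sigma$-algebras $\cH_{S\cup\{i\}}$ and $\cH_{L\setminus\{i\}}$ are conditionally independent given $\cH_S$. For each $Z\subseteq L$ with $|Z|\le k$, let $P^0_Z,P^1_Z\in\cH_{L\setminus Z}$ be events that cover the space. Put $Q^b=\bigcup_{|Z|\le k}P^b_Z$. Then almost surely
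\[
\max_{b\in\{0,1\}}\mu(Q^b\mid\cH_\emptyset)\ge1-\delta .
\]
\end{lemma}
\begin{proof}
At a given sample point, call $Z\subseteq L$ \emph{closed} if $P^0_{Z'}$ fails for every $Z'\supseteq Z$ with $|Z'|\le k$. Supersets of closed sets are closed, and all sets of size $k+1$ are closed. Let $d$ be the least size of a closed set, and let $d_i$ be the least size of a closed set containing $i$. Then $d\le d_i\le d+1$. Moreover, $d_i$ depends only on events $P^0_{Z'}$ with $i\in Z'$, so it is $\cH_{L\setminus\{i\}}$-measurable.

Identify $L$ with $[m]$, and let $M_i=\E[d\mid\cH_{[i]}]$, so that $M_m=d$. By conditional independence,
\[
N_i:=\E[d_i\mid\cH_{[i]}]=\E[d_i\mid\cH_{[i-1]}].
\]
Thus $M_i$ lies in $[N_i-1,N_i]$, an interval of length one determined by $\cH_{[i-1]}$. By the Azuma--Hoeffding inequality, each of the events $d\le M_0-k/2$ and $d\ge M_0+k/2$ has probability at most $e^{-2(k/2)^2/m}\le\delta$ given $\cH_\emptyset$.

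If $Q^0$ fails, then $d=0$. If $Q^1$ fails, then $P^0_Z$ holds whenever $|Z|\le k$, so $d=k+1$. Hence $b=0$ works on the event $M_0\ge k/2$, and $b=1$ works on its complement.
\end{proof}

Call a position $\alpha$ of depth $s$ \emph{admissible} if $|L(\alpha)|>k(R-s)$. If $\alpha$ is admissible, $s<R$ and $|Z|\le k$, then $\alpha[Z]$ is admissible.

\begin{definition}[Potency]
For admissible $\alpha$ we define events $P^b_\alpha\in\cF_\alpha$ by backward induction on the depth. At depth $R$, $P^b_\alpha$ is the event that some live party sent $b$ in round $R$. At smaller depths,
\[
Q^b_\alpha=\bigcup_{Z\subseteq L(\alpha),\ |Z|\le k}P^b_{\alpha[Z]},
\qquad
P^b_\alpha=\big\{\mu(Q^b_\alpha\mid\cF_\alpha)\ge1-\delta\big\}.
\]
We say that $\alpha$ is \emph{$b$-potent} when $P^b_\alpha$ holds.
\end{definition}

\begin{lemma}\label{lem:potency}
Almost surely, every admissible position is $0$-potent or $1$-potent. If $\alpha\equiv\beta$ are admissible, then $P^b_\alpha=P^b_\beta$.
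\end{lemma}
\begin{proof}
Both claims are clear at depth $R$. Let $\alpha$ have smaller depth and live set $L$, and assume both claims at the next depth.

For $S\subseteq L$, put $\gamma=\alpha[L\setminus S]$ and $\cH_S=\cF_\gamma$. Then $\cH_\emptyset=\cF_\alpha$. The next message of a party is computable from $T_\alpha$ and its tape. So for $i\in L\setminus S$, (F1) gives
\[
\cH_{S\cup\{i\}}\subseteq\cF_\gamma(\{i\}),\qquad
\cH_{L\setminus\{i\}}\subseteq\cF_\gamma([n]\setminus\{i\}).
\]
By Lemma~\ref{lem:independence}, the hypothesis of Lemma~\ref{lem:hiding} holds. Applying that lemma with $P^b_Z=P^b_{\alpha[Z]}$ proves the first claim.

For the second claim, $Q^b_\alpha\in\cF_\alpha(L)$ by (F1), so Lemma~\ref{lem:independence} gives
\begin{equation}\label{eq:dead}
\mu(Q^b_\alpha\mid\cF_\alpha)=\mu\big(Q^b_\alpha\mid\cF_\alpha(\bar L)\big),
\end{equation}
and likewise for $\beta$. By induction, $Q^b_\alpha=Q^b_\beta$. The live parties compose the same messages in $\alpha$ and $\beta$, and all other messages of either position can be recomputed from these, the setup and $\omega_{\bar L}$. Hence $\cF_\alpha(\bar L)=\cF_\beta(\bar L)$, and the right side of \eqref{eq:dead} is the same for $\alpha$ and $\beta$.
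\end{proof}

\subsection{The Attack}

A \emph{move} from a position $\rho$ is an extension of $\rho$ by one round in which all of $L(\rho)$ compose messages. Moves are exactly the choices of a crash adversary. Every move from $\rho$ has transcript $T_{\rho[\emptyset]}$, which is what the adversary has seen when it chooses. The move that crashes $Z$ and delivers none of their messages is equivalent to $\rho[Z]$.

The attack crashes at most $k+1$ parties per round. So a position $\rho$ of depth $s$ that it can reach has $|L(\rho)|\ge n-s(k+1)\ge k(R-s)+2$. In particular, $\rho$ and every $\rho-p$ are admissible.

Call such a position $\rho$ \emph{critical} if, for some $b$ and $p$, $\rho$ is $b$-potent and $\rho-p$ is $(1-b)$-potent. A \emph{chain} is a sequence of such positions in which consecutive terms $\beta,\beta'$ satisfy $\beta'=\beta-p$ or $\beta-p\equiv\beta'-p$ for some $p$.

\begin{lemma}\label{lem:chain}
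A chain with one $0$-potent end and one $1$-potent end contains a critical position.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:potency}. A position $\beta$ that is potent for both values is critical, since $\beta-p$ is potent for some value. If there is no such position, then some consecutive $\beta,\beta'$ are potent for opposite values. If $\beta'=\beta-p$, then $\beta$ is critical. Otherwise $\beta-p$ and $\beta'-p$ are both $c$-potent for some $c$, and whichever of $\beta,\beta'$ is $(1-c)$-potent is critical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We first describe a strategy in the limit space. It chooses the inputs measurably with respect to the $\sigma$-algebra $\cF_\alpha$ shared by all positions of depth $0$. From a position $\rho$, it chooses a move $\cF_{\rho[\emptyset]}$-measurably. Hence the event of reaching $\rho$ lies in $\cF_\rho$. Ties are broken by a fixed order.

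\paragraph{Choosing the inputs}
Consider the positions of depth $0$ with all parties live. Changing the inputs one at a time gives a chain from the all-$0$ vector to the all-$1$ vector. If the all-$(1-b)$ vector is $b$-potent for some $b$, the strategy chooses it and tries to remain $b$-potent. Otherwise the all-$b$ vector is $b$-potent for both values of $b$. By Lemma~\ref{lem:chain} some input vector is then critical, and the strategy chooses it and tries to remain critical.

\paragraph{Remaining potent}
If $\rho$ is $b$-potent, then with probability at least $1-\delta$ given $\cF_\rho$, some $\rho[Z]$ with $|Z|\le k$ is $b$-potent. The strategy makes the equivalent move.

\paragraph{Remaining critical}
Let $\rho$ be critical with witnesses $b$ and $p$. Since $\cF_{\rho-p}=\cF_\rho$, both $Q^b_\rho$ and $Q^{1-b}_{\rho-p}$ hold with probability at least $1-2\delta$ given $\cF_\rho$. In that case there are sets $W_0,W_1$ of size at most $k+1$ such that $\rho[W_0]$ is $0$-potent and $\rho[W_1]$ is $1$-potent. The move $\rho[\emptyset]$ is $c$-potent for some $c$.

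Starting from $\rho[\emptyset]$, treat the members of $W_{1-c}$ in turn. For each of them, first delete it from the live set, and then withdraw its new message from the live parties one at a time. Withdrawing a message from a party $j$ changes only the view of $j$. So we obtain a chain of moves, each with at most $k+1$ new crashes, whose last term is equivalent to $\rho[W_{1-c}]$. By Lemma~\ref{lem:chain}, one of these moves is critical, and the strategy makes it.

\smallskip
If no suitable move exists, the strategy crashes nobody from then on. With probability at least $1-2R\delta$ this never happens. A critical position of depth $R$ has live parties with different outputs. A $b$-potent position of depth $R$ has a live party with output $b$, while in that case all inputs were $1-b$. Either way, the execution fails.

\paragraph{Making the strategy efficient}
The strategy consists of finitely many measurable choices, each with finitely many values. By (F2), we can replace each choice by a function of finitely many tests of the same type, so that with $\mu$-probability at least $1-\eta/2$ no choice changes. We keep only moves with at most $k+1$ new crashes. A PPT crash adversary can evaluate these tests, using its own coins as the public tape. It crashes at most $R(k+1)\le t$ parties. The event that it ends in a failing position is a Boolean combination of finitely many tests. So along $\Lambda$, the probability of this event converges to its $\mu$-probability, which is at least $1-2R\delta-\eta/2$.
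\end{proof}

\begin{corollary}\label{cor:expected}
If io-key agreement does not exist, then a protocol of round complexity at most $E$ against $t$ crashes has $E=\Omega\big(t/\sqrt{n\log(2+t/\sqrt n)}\big)$.
\end{corollary}
\begin{proof}
We may assume $t\le n-2$. Stop the protocol after $R-1=\lceil4E\rceil$ rounds, and let undecided parties output $0$. By Markov's inequality, every PPT adversary makes this protocol fail with probability at most $1/2$ for all large $\lambda$. Let $k=\lceil\sqrt{2n\ln(8R)}\rceil$, so that $2R\delta\le1/4$. Theorem~\ref{thm:lower} then forces $t<R(k+1)$. With $u=t/\sqrt n$, this says $u=O(R\sqrt{\ln(8R)})$. Either $R\ge u$ or $\ln(8R)=O(\log(2+u))$. In both cases $R=\Omega(u/\sqrt{\log(2+u)})$, and $R\le6E$.
\end{proof}

\begin{corollary}\label{cor:growing}
Let $n=n(\lambda)\to\infty$ be polynomially bounded and efficiently computable, and let $\theta>0$ be a constant. If some protocol has constant round complexity against $\theta n$ crashes, then io-key agreement exists.
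\end{corollary}
\begin{proof}
Fix $m$, and split the parties into $m$ nonempty groups of size at most $2n/m$. Let one party simulate each group, giving its input to all members and copying the output of the first. This $m$-party protocol has the same round complexity against $\lfloor\theta m/2\rfloor$ crashes. For large $m$, this is below the bound of Corollary~\ref{cor:expected}.
\end{proof}

\section{A Protocol from One-Way Functions}\label{sec:upper}

In this section $t<n/3$, bits are written as $\pm1$, and one-way functions are secure against polynomial-size circuits.

\subsection{Building Blocks}

\paragraph{Commitments}
Each session of a commitment scheme carries an identity. A \emph{man in the middle} is a non-uniform PPT machine that receives polynomially many commitments from honest senders (the left sessions) and sends polynomially many to honest receivers (the right sessions), under any schedule. No right identity may equal a left identity. The value of a right session is the unique value to which it can be opened, or $\bot$ if there is no such unique value.

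\begin{theorem}[Lin and Pass \cite{LP15}]\label{thm:nmc}
If one-way functions exist, there is a constant-round, statistically binding commitment scheme that is concurrently non-malleable. That is, the joint distributions of the view of a man in the middle and the values of its right sessions are computationally indistinguishable for any two choices of the left values.
\end{theorem}

\paragraph{Grading}
The following two-round procedure $\Grade$ is the echo stage of gradecast \cite{FM97}. Each party sends its argument, a value or $\bot$, to everyone. A party that receives the same value $v\ne\bot$ from $n-t$ parties sends $v$ to everyone in the second round. A party returns $v$ with grade $2$ if it receives $v$ from $n-t$ parties in the second round, and otherwise with grade $1$ if it receives $v$ from $t+1$ parties. If neither holds for any $v$, it returns grade $0$.

\begin{lemma}\label{lem:grade}
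The following hold for the parties that are uncorrupted at the end of a call to $\Grade$.
\begin{enumerate}[label=(G\arabic*)]
\item If $n-t$ of them have argument $v\ne\bot$, then all return $v$ with grade $2$.
\item At most one value is returned with positive grade, and some party received that value from $n-t$ parties in the first round.
\item If one of them returns grade $2$, then none returns grade $0$.
\end{enumerate}
\end{lemma}

\paragraph{Committees}
Let $M=n^3$ and $w=\lfloor\sqrt n/(100\ln n)\rfloor$. Given sets $C_1,\dots,C_M\subseteq[n]$, vectors $c_1,\dots,c_n\in\{\pm1\}^M$ and a set $W\subseteq[n]$, define
\[
Y_W=\sum_{\ell=1}^M\ \prod_{j\in C_\ell\setminus W}c_j(\ell).
\]

\begin{lemma}\label{lem:committees}
For all $n$ at least an absolute constant $n_0$, there are sets $C_1,\dots,C_M$ with the following property. Fix $B\subseteq[n]$ with $|B|\le t$, vectors $(c_j)_{j\in B}$ and a sign $b$. Draw $(c_j)_{j\notin B}$ uniformly and independently. Then with probability at least $1/4$,
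\begin{equation}\label{eq:lucky}
bY_W>0\quad\text{for every $W$ with $|W|\le w$ and $|B\cup W|\le t$.}
\end{equation}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:deferred}.

\subsection{The Protocol and its Round Complexity}

At the start, each party $j$ draws a uniform vector $c^s_j\in\{\pm1\}^M$ for every $s\le\lambda$. It commits to $c^s_j$ toward every party $i$ under the identity $(j,i,s)$. All sessions run in parallel. Each party $i$ sets $v_i$ to its input and starts with an empty blacklist. It then runs the following steps in phases $s=1,2,\dots$, each of which takes five rounds.

\begin{enumerate}
\item Let $(v,g)=\Grade(v_i)$. If $g\ge1$, set $v_i=v$. If $g=2$ and $i$ has no output yet, output $v$.
\item Open $c^s_i$ to every party. For each $j$, let $a_{ij}$ be the vector in $\{\pm1\}^M$ that $j$ validly opened to $i$. Let $a_{ij}=\bot$ if there is none or if $j$ is on the blacklist.
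\item For all $j$ in parallel, let $(\hat c_{ij},g_{ij})=\Grade(a_{ij})$. If $g_{ij}<2$, add $j$ to the blacklist. If $g_{ij}=0$, let $\hat c_{ij}$ be the all-ones vector $\mathbf1$.
\item If $g=0$, set $v_i$ to the sign of $\sum_{\ell}\prod_{j\in C_\ell}\hat c_{ij}(\ell)$, breaking ties toward $+1$.
\end{enumerate}

If $s>\lambda$ or $n<n_0$, steps 2 and 3 are skipped and step 4 uses a fresh private coin. A party that outputs in phase $s$ halts after phase $s+1$.

\begin{theorem}\label{thm:upper}
This protocol always satisfies the agreement and validity requirements of Byzantine agreement. Against every PPT Byzantine adversary and for all sufficiently large $\lambda$, it takes $O(1+t\log n/\sqrt n)$ rounds in expectation.
\end{theorem}
\begin{proof}
Validity follows from (G1). Consider the first phase in which an uncorrupted party outputs a value $v$. By (G2) and (G3), all uncorrupted parties end that phase holding $v$. By (G1), all have output $v$ by the next phase. This proves agreement.

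Call a phase \emph{open} if, by the end of its step 1, no party has output while uncorrupted. If $N$ phases are open, the protocol takes $O(1+N)$ rounds. In an open phase, let $b$ be the value returned with positive grade in step 1, or $+1$ if there is none. If every uncorrupted party obtains $b$ as its coin in step 4, then by (G1) the phase is the last open one. With private coins this has probability at least $2^{-n}$, which settles the case $n<n_0$. Assume from now on that $n\ge n_0$.

\paragraph{Caught parties}
Say that $j$ is \emph{caught} in the first open phase at whose end some uncorrupted $i$ has $g_{ij}=0$. By (G3), all uncorrupted parties then blacklist $j$. By (G2), they all give $j$ grade $0$ in later phases. By (G1) and induction, uncorrupted parties give each other grade $2$ in every open phase. So only corrupted parties are caught.

\paragraph{Lucky phases}
Fix an open phase $s\le\lambda$. Let $B$ be the set of parties corrupted by the end of step 1, and let $K\subseteq B$ be those already caught. Put $c_j=c^s_j$ for $j\notin B$ and $c_j=\mathbf1$ for $j\in K$. For $j\in B\setminus K$, let $c_j$ be the vector of $\{\pm1\}^M$ that is the value of the largest number of $j$'s phase-$s$ commitments toward $\bar B$, with ties broken by a fixed order. Call the phase \emph{lucky} if \eqref{eq:lucky} holds for these $B$, $b$ and $(c_j)$. We claim that for some negligible $\nu$ and all $s\le\lambda$,
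\begin{equation}\label{eq:prob}
\Pr(\text{phase $s$ is open and lucky})\ge\tfrac14\Pr(\text{phase $s$ is open})-\nu(\lambda).
\end{equation}

To see this, fix a set $B$ and construct a man in the middle. Its left sessions are the phase-$s$ commitments from $\bar B$. Its right sessions are the phase-$s$ commitments from $B$ toward $\bar B$. It simulates the adversary and everything else through step 1 of phase $s$, and it stops if a party of $\bar B$ is corrupted. The simulation is exact, because until then the parties of $\bar B$ use the values and coins of these sessions nowhere else.

The view of this machine determines whether phase $s$ is open with corrupted set $B$, and if so it determines $b$ and $K$. Together with the values of the right sessions, it also determines $(c_j)_{j\in B}$. These data range over a set whose size does not depend on $\lambda$. By Theorem~\ref{thm:nmc}, their distribution changes negligibly when $(c^s_j)_{j\notin B}$ is changed. So, up to negligible statistical distance, these uniform vectors are independent of the data. Lemma~\ref{lem:committees} and a sum over $B$ give \eqref{eq:prob}. The error is uniform in $s$, since the worst $s$ can be given as advice.

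\paragraph{Counting lucky phases}
We bound the number of open lucky phases, assuming that no commitment toward an uncorrupted party can be opened in two ways. This assumption fails with negligible probability. Call an open phase \emph{costly} if
\begin{enumerate}[label=(\roman*)]
\item more than $w$ parties are caught in it, or
\item at its end, some uncorrupted $i$ has $g_{ij}\ge1$ and $\hat c_{ij}\ne c_j$ for some $j$.
\end{enumerate}
In a lucky phase that is not costly, each uncorrupted $i$ computes $Y_W$ in step 4, where $W=\{j\notin K:g_{ij}=0\}$. Here $|W|\le w$, and all of $B\cup W$ is corrupted. So every coin equals $b$, and the phase is the last open one.

Case (i) occurs at most $t/(w+1)$ times. In case (ii), let $f=|B|$, and let $f'$ be the number of parties corrupted by the end of the phase. We have $j\notin K$. The vector $\hat c_{ij}$ is the value of at most $(n-f)/2$ of $j$'s commitments toward $\bar B$, and of none if $j\notin B$. By (G2),
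\[
n-t\le\frac{n-f}2+f',\qquad\text{so}\qquad 0\le2(t-f')\le4t-n-f<t-f .
\]
Thus case (ii) requires $t\ge n/4$, and each occurrence more than halves the number of remaining corruptions. It therefore never occurs if $t<n/4$, and otherwise occurs at most $1+\log_2t=O(t/\sqrt n)$ times.

In total there are $O(1+t\log n/\sqrt n)$ open lucky phases. Summing \eqref{eq:prob} over $s\le\lambda$ gives
\[
\E[\min\{N,\lambda\}]=O(1+t\log n/\sqrt n)
\]
for all large $\lambda$. By Markov's inequality, $\Pr(N\ge\lambda)\to0$ as $\lambda\to\infty$. The phases with private coins add at most $2^n\,\Pr(N\ge\lambda)$ to $\E[N]$, and this also tends to $0$.
\end{proof}

\appendix
\section{Deferred Proofs from Section~\ref{sec:upper}}\label{app:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:grade}]
For (G1), every uncorrupted party receives $v$ from $n-t$ parties in both rounds. For (G2), two sets of $n-t$ senders share at least $n-2t>t$ members, one of which is uncorrupted. So all uncorrupted parties that speak in the second round send the same value. A value with positive grade was sent in the second round by $t+1$ parties, and hence by an uncorrupted one. For (G3), a value with grade $2$ was sent in the second round by at least $n-2t\ge t+1$ uncorrupted parties, and everyone receives their messages.
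\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:committees}]
Let $D=\lceil3\log_3n\rceil$, so that $D\le3\ln n$ for large $n$. Form each $C_\ell$ from $D$ independent uniform elements of $[n]$. A fixed set of at most $n/3$ parties contains $C_\ell$ with probability at most $3^{-D}\le1/M$. So it contains $n$ or more committees with probability at most $\binom MnM^{-n}\le1/n!$. By a Chernoff bound, a fixed party belongs to more than $2DM/n$ committees with probability at most $e^{-DM/(3n)}$. Since $2^n/n!+ne^{-DM/(3n)}\to0$, we can fix committees such that
\begin{enumerate}[label=(\alph*)]
\item every set of at most $n/3$ parties contains at most $n$ committees, and
\item every party belongs to at most $2DM/n$ committees.
\end{enumerate}

By (a), $Y_\emptyset$ is a sum of at least $M-n$ independent uniform signs and at most $n$ fixed signs. Since $n=o(\sqrt M)$, the central limit theorem gives $\Pr(bY_\emptyset\ge\sqrt M/2)\ge0.3$ for large $n$.

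Fix a nonempty $W$ as in \eqref{eq:lucky}. By (b), at most $2wDM/n$ committees meet $W$, and
\[
Y_\emptyset-Y_W=\sum_{\ell:\,C_\ell\cap W\ne\emptyset}\ \prod_{j\in C_\ell}c_j(\ell)
\ -\sum_{\ell:\,C_\ell\cap W\ne\emptyset}\ \prod_{j\in C_\ell\setminus W}c_j(\ell).
\]
In each of the two sums, the terms with $C_\ell\not\subseteq B\cup W$ are independent uniform signs. By (a), there are at most $n$ other terms. By Hoeffding's inequality, each sum exceeds $\sqrt M/8+n$ in absolute value with probability at most
\[
2\exp\Big(-\frac{n}{256\,wD}\Big)\le2e^{-\sqrt n/8}.
\]
There are at most $(n+1)^w\le e^{\sqrt n/50}$ choices of $W$. So with probability at least $0.3-4e^{-\sqrt n/10}\ge1/4$, every such $W$ satisfies
\[
bY_W\ge\frac{\sqrt M}2-\frac{\sqrt M}4-2n>0,
\]
provided that $n$ is large.
\end{proof}

\end{document}
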